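\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathcal{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\vn}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dft}{\operatorname{def}}
\newcommand{\KK}{\operatorname{KK}}

\title{Lifting properties do not make amenable traces quasidiagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

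\begin{document}

\begin{abstract}
We construct a separable, unital, simple $C^*$-algebra with the weak expectation property and the local lifting property whose unique trace is amenable but not quasidiagonal. It is stably finite but not MF, and it fails the UCT. A second such example has the global lifting property in place of these two properties.
\end{abstract}

\maketitle

\section*{Introduction}

Since Voiculescu's theorem on homotopy invariance \cite{Voi}, topology has been behind most of the results which produce quasidiagonal approximations. Brown \cite{Br} introduced quasidiagonal traces and asked whether every amenable trace is quasidiagonal. This holds for cones \cite{BCW}. It also holds for faithful traces on separable exact $C^*$-algebras satisfying the UCT, by the theorem of Tikuisis, White, and Winter \cite{TWW} and its extension by Gabe \cite{Gabe} (see also \cite{Sch}). Neagu \cite{Nea} proved that a positive answer passes along homotopy domination to separable exact algebras with a faithful amenable trace, and Shulman \cite{Shu} removed the faithfulness assumption. Lin \cite{Lin} has recently announced that the UCT is not needed for simple unital nuclear algebras. In general, however, the answer is negative. Ozawa \cite{Oz} showed that the hyperfinite $\mathrm{II}_1$-factor $\R$ is not quasidiagonal, and Moradi \cite{Mor} found an amenable, non-quasidiagonal trace on a residually finite dimensional algebra.

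One would like to know which consequence of nuclearity can exclude such examples. The usual candidates are exactness, the weak expectation property (WEP), and the lifting property (LP) or its local version (LLP). The WEP alone is not enough, since $\R$ has it. But $\R$ fails the LLP \cite{JP}, and classical pathologies of quasidiagonality, such as Wassermann's \cite{Was}, come from a failure of lifting. Moreover, the LLP and the WEP together are very close to nuclearity. They force $A\odot A^{\mathrm{op}}$ to have a unique $C^*$-norm \cite{Kir}, and no non-nuclear algebra with both properties was known before Pisier's work \cite{Pis20}.

\begin{question}\label{q1}
Let $A$ be a separable $C^*$-algebra with the LP, or with both the LLP and the WEP. Are the amenable traces on $A$ quasidiagonal? If $A$ is stably finite, is it quasidiagonal? Does $A$ satisfy the UCT?
\end{question}

For nuclear algebras, these are Brown's question, the Blackadar--Kirchberg problem \cite{BK}, and the UCT problem (see \cite{STW}). We will show that all three have negative answers in both classes, even for very regular simple algebras. Write $\Q$ for the universal UHF-algebra.

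\begin{introthm}\label{thmA}
There are separable, unital, simple, $\Q$-stable $C^*$-subalgebras $B_1$ and $B_2$ of $\R$ such that $B_1$ has the LP, $B_2$ has the LLP and the WEP, and the following hold for both $B=B_1$ and $B=B_2$.
\begin{enumerate}[(i)]
\item $B$ has real rank zero, stable rank one, and a unique trace $\tau$, which is amenable.
\item Every $^*$-homomorphism $B\to\prod_n\M_{k(n)}/\bigoplus_n\M_{k(n)}$ is zero. Thus $B$ is stably finite but not MF, and $\tau$ is not quasidiagonal.
\item There is $\kappa\in K_0(B)$ with $\tau(\kappa)\neq0$ which is sent to zero by every element of $\KK(B,\Q)$. Thus $B$ does not satisfy the UCT.
\end{enumerate}
\end{introthm}

To our knowledge, no earlier counterexample to any of the three statements was known to have the LLP. We first find a residually finite dimensional algebra with the LP and a faithful amenable trace which is not quasidiagonal. We then pass to simple algebras using the following embedding theorem.

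\begin{introthm}\label{thmB}
Let $A\subseteq\R$ be a separable unital $C^*$-subalgebra with the LP (respectively, the LLP). Then there is a separable, simple, $\Q$-stable $C^*$-algebra $B$ with
\[
A\otimes1\subseteq B\subseteq\R\vn\R
\]
which has a unique normalised $2$-quasitrace and the LP (respectively, the LLP and the WEP).
\end{introthm}

The underlying obstruction comes from Ozawa's idea \cite{Oz} of arranging representations of a Kazhdan group in an infinite ladder of finite trace. Moradi \cite{Mor} expressed this as a recurrence between ranks which eventually vanish. We need a version which also applies to formal differences of matrix models, since it is for such differences that we can solve the lifting problem. The lifting argument combines homotopy symmetry, in the sense of Dadarlat and Loring \cite{DL}, with soft relations, as used by Loring and Shulman \cite{LS} and by Enders and Shulman \cite{ES} (see also \cite{Shu}). For Theorem \ref{thmB} we freely adjoin solutions to operator inequalities, in the spirit of existentially closed algebras \cite{GS}. The point is that this can be done while keeping both the lifting property and a faithful trace.

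Our examples are not exact, and we do not settle Brown's question for exact or nuclear algebras. Recall that nuclearity is equivalent to exactness together with the WEP. Theorem \ref{thmA} shows that the LLP cannot take the place of exactness in a proof of any of the three statements above.

\section{Preliminaries and the residually finite dimensional case}

By a \emph{trace} we mean a tracial state. We write $\tr$ for the trace on $\R$ or on a matrix algebra $\M_k$, and $\otimes$ for the minimal tensor product. Given a sequence of $C^*$-algebras $D_n$, put $(D_n)_\infty=\prod_nD_n/\bigoplus_nD_n$. This is the inductive limit of the algebras $\prod_{n\geq N}D_n$, so there is a natural homomorphism
\[
\ind:K_0\big((D_n)_\infty\big)\to\prod_nK_0(D_n)\Big/\bigoplus_nK_0(D_n).
\]
When the $D_n$ are matrix algebras, it is computed by lifting projections and taking ranks.

\begin{defn}
Let $A$ be a separable unital $C^*$-algebra.
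\begin{enumerate}
\item A trace $\tau$ is \emph{amenable} if there are ucp maps $\phi_n:A\to\M_{k(n)}$ with $\tr(\phi_n(a))\to\tau(a)$ and $\|\phi_n(ab)-\phi_n(a)\phi_n(b)\|_2\to0$ for all $a,b\in A$. It is \emph{quasidiagonal} if the second limit can be taken in the operator norm.
\item $A$ is \emph{MF} if it embeds into some $(\M_{k(n)})_\infty$.
\item $A$ has the \emph{LP} if every ucp map from $A$ to a quotient $D/I$ has a ucp lift to $D$. It has the \emph{LLP} if such a lift exists on each finite dimensional operator subsystem of $A$.
\item $A\subseteq\B(H)$ has the \emph{WEP} if the inclusion $A\subseteq A^{**}$ extends to a ucp map $\B(H)\to A^{**}$.
\end{enumerate}
\end{defn}

The restriction of $\tr$ to a unital subalgebra of $\R$ is amenable, as one sees from the conditional expectations onto matrix subalgebras. Throughout, $P$ denotes the full group $C^*$-algebra of the free group on countably many generators, faithfully represented on a separable Hilbert space $H$. We will use the following results of Kirchberg (see \cite[Sections 13.1 and 13.2]{BO}).

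\begin{prop}\label{kirchberg}
The algebra $P$ has the LP. A unital $C^*$-algebra $A$ has the LLP if and only if $A\otimes_{\max}\B(\ell^2)=A\otimes\B(\ell^2)$, and it has the WEP if and only if $P\otimes_{\max}A=P\otimes A$.
\end{prop}

The next criterion, which is essentially known (cf.\ \cite[Section 3]{OzQ}), lets us treat the two lifting properties together.

\begin{lemma}\label{criterion}
Let $\varpi:P\to A$ be a surjective $^*$-homomorphism, and let $D$ be either $P$ or $\B(H)$. Suppose there are cpc maps $\psi_n:A\to D$ such that $\operatorname{dist}(\psi_n(a),\varpi^{-1}(a))\to0$ for all $a\in A$. Then $A$ has the LP if $D=P$, and the LLP if $D=\B(H)$.
\end{lemma}

\begin{proof}
If $D=P$, then $\varpi\circ\psi_n\to\id_A$ pointwise. By a theorem of Arveson, the liftable cpc maps on a separable algebra are closed in the point-norm topology \cite[Lemma C.2]{BO}. So $\varpi$ has a cpc section $\psi$. Adding $\omega(\cdot)(1-\psi(1))$ for a state $\omega$ makes it unital, and $A$ then inherits the LP from $P$.

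If $D=\B(H)$, let $x=\sum_ia_i\otimes b_i\in A\odot\B(\ell^2)$, and choose lifts $a_{i,n}\in P$ of $a_i$ with $\|a_{i,n}-\psi_n(a_i)\|\to0$. By Proposition \ref{kirchberg},
\[
\|x\|_{\max}\leq\Big\|\sum_ia_{i,n}\otimes b_i\Big\|_{\max}=\Big\|\sum_ia_{i,n}\otimes b_i\Big\|_{\min}\leq\|x\|_{\min}+o(1).
\]
Hence $A$ has the LLP.
\end{proof}

With $\varpi$ as above, let $(e_n)$ be an approximate unit of $\ker\varpi$ which is quasicentral in $P$. The element $(1-e_n)_n$ of $(P)_\infty$ commutes with $P$ and annihilates $\ker\varpi$. So there is a $^*$-homomorphism
\begin{equation}\label{cone}
\Phi:C_0((0,1])\otimes A\to(P)_\infty,\qquad\Phi(f\otimes\varpi(y))=(f(1-e_n)y)_n.
\end{equation}
Composing $\Phi$ with $\varpi$ in each coordinate gives evaluation at $1$.

We now set up the obstruction. Fix a countable group $\Gamma$ with property (T) and a representation $V:\Gamma\to U(d)$ with infinite image. For instance, take a dense Kazhdan subgroup of $SO(5)$ (see \cite[Section 6.4]{BHV}). If $v$ is a unitary representation of $\Gamma$ in a unital $C^*$-algebra, let $z(v)$ be the image of the Kazhdan projection of $C^*(\Gamma)$. On any Hilbert space, this is the projection onto the invariant vectors.

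\begin{lemma}\label{ladder}
There are a unitary representation $u:\Gamma\to U(\R)$ and a unitary $\Omega\in\M_{d+1}(\R)$ such that
\begin{equation}\label{shift}
\Omega\,(1_{d+1}\otimes u(g))\,\Omega^*=(V(g)\otimes u(g))\oplus1\qquad(g\in\Gamma).
\end{equation}
\end{lemma}

\begin{proof}
The numbers $t_j=d^j/(d+1)^{j+1}$, $j\geq0$, sum to $1$. Choose a normal unital embedding $\iota:\prod_{j\geq0}\M_d^{\otimes j}\to\R$ under which the unit of the $j$th factor has trace $t_j$, and put $u(g)=\iota((V(g)^{\otimes j})_j)$. Consider the two normal unital $^*$-homomorphisms into $\M_{d+1}(\R)$ given by
\[
x\mapsto1_{d+1}\otimes\iota(x)\qquad\text{and}\qquad x\mapsto(\id_{\M_d}\otimes\iota)\big((x_{j+1})_{j\geq0}\big)\oplus x_01.
\]
They induce the same trace, since $(d+1)t_0=1$ and $(d+1)t_{j+1}=dt_j$. So they are unitarily equivalent, and evaluating at $(V(g)^{\otimes j})_j$ gives \eqref{shift}.
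\end{proof}

Let $W\subseteq\R$ be the $C^*$-algebra generated by $u(\Gamma)$ and the entries of $\Omega$. It is finitely generated, because $\Gamma$ is. The next result says that a matrix model which commutes with an action of $W$ is trivial in $K$-theory.

\begin{prop}\label{obstruction}
Let $C$ be a nuclear $C^*$-algebra and let $\psi:C\otimes W\to(\M_{k(n)})_\infty$ be a $^*$-homomorphism. Then $\ind\psi_*(\beta\times[1_W])=0$ for every $\beta\in K_0(C)$.
\end{prop}

\begin{proof}
Let $(\delta_n)$ be a sequence of integers representing $\ind\psi_*(\beta\times[1_W])$. For any unital $C^*$-algebra $E$, the map $\psi$ induces a $^*$-homomorphism
\[
\psi_E:C\otimes(W\otimes_{\max}E)\to(\M_{k(n)}\otimes E)_\infty.
\]
For $y\in K_0(W\otimes_{\max}E)$, put $\langle y\rangle=\ind(\psi_E)_*(\beta\times y)$. This is additive in $y$ and natural in $E$. In particular, $\langle[1\otimes z]\rangle=(\delta_n[z])_n$ for any projection $z\in E$.

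Take $E=C^*(\Gamma)$, with universal representation $v$. Put $e=z(u\otimes v)\in W\otimes_{\max}E$, and let $y_n\in K_0(E)$ represent $\langle[e]\rangle$. Let $\Delta:E\to\M_d(E)$ be induced by $V\otimes v$. Tensoring \eqref{shift} with $v$ and taking Kazhdan projections gives
\[
(d+1)[e]=(\id\otimes\Delta)_*[e]+[1\otimes z(v)].
\]
Hence, for all large $n$,
\begin{equation}\label{recurrence}
(d+1)y_n=\Delta_*y_n+\delta_n[z(v)]\quad\text{in }K_0(E).
\end{equation}

By property (T), each finite dimensional irreducible representation $\sigma$ of $\Gamma$ corresponds to a direct summand $\M_{\dim\sigma}$ of $E$ \cite[Theorem 17.2.4]{BO}. Let $I$ be the $c_0$-sum of these ideals. We claim that
\begin{equation}\label{ghost}
\psi_E(C\otimes e)\subseteq(\M_{k(n)}\otimes I)_\infty.
\end{equation}
Represent $E/I$ faithfully on a Hilbert space $K$. The resulting representation $\rho$ of $\Gamma$ has no non-zero finite dimensional subrepresentation. If \eqref{ghost} fails, then for some $c\in C$ the image $x$ of $\psi_E(c\otimes e)$ in $(\M_{k(n)}\otimes\B(K))_\infty$ is non-zero. By density, we may assume that $c'c=c$ for a positive contraction $c'\in C$. Then $(\psi(c'\otimes u(g))\otimes\rho(g))x=x$ for all $g$. Lift $\psi(c'\otimes u(g))$ to contractions $T_{g,n}\in\M_{k(n)}$. Along a subsequence, the ranges of a lift of $x$ contain unit vectors $\xi_n\in\C^{k(n)}\otimes K$ with
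\[
\|(T_{g,n}\otimes\rho(g))\xi_n-\xi_n\|\to0\qquad(g\in\Gamma).
\]
In particular, $\|(T_{g,n}\otimes1)\xi_n\|\to1$, so $\|(T_{g,n}^*T_{g,n}\otimes1)\xi_n-\xi_n\|\to0$. It follows that
\[
\langle(1\otimes b)\xi_n,\xi_n\rangle-\langle(1\otimes\rho(g)^*b\rho(g))\xi_n,\xi_n\rangle\to0
\]
uniformly over contractions $b\in\B(K)$. Thus the density operators $S_n$ of the states $b\mapsto\langle(1\otimes b)\xi_n,\xi_n\rangle$ are asymptotically invariant in trace norm under conjugation by $\rho$. By the Powers--St\o rmer inequality, the $S_n^{1/2}$ are asymptotically invariant unit vectors in the Hilbert--Schmidt operators. Property (T) now gives a non-zero Hilbert--Schmidt operator commuting with $\rho(\Gamma)$, and hence a finite dimensional subrepresentation. This contradiction proves \eqref{ghost}.

By \eqref{ghost}, $y_n$ lies in the image of $K_0(I)$ for all large $n$. Fix such an $n$ for which \eqref{recurrence} also holds. For a finite dimensional unitary representation $\sigma$, put $m(\sigma)=\sigma_*(y_n)\in\mathbb{Z}$. Then $m$ is additive and vanishes on all but finitely many irreducible representations. In particular, $|m(\sigma)|$ is bounded by a constant multiple of $\dim\sigma$. By \eqref{recurrence},
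\[
(d+1)m(\sigma)=m(V\otimes\sigma)+\delta_n\dim\sigma^\Gamma.
\]
Iterating, and using that $(d+1)^{-j}m(V^{\otimes j}\otimes\sigma)\to0$, we obtain
\[
m(\sigma)=\delta_n\sum_{j\geq0}(d+1)^{-j-1}\dim(V^{\otimes j}\otimes\sigma)^\Gamma.
\]
The sum is positive whenever $\overline\sigma$ occurs in a tensor power of $V$. This happens for infinitely many irreducible $\sigma$. Indeed, otherwise the matrix coefficients of $V$ would generate a finite dimensional algebra of functions separating the points of the infinite set $V(\Gamma)$. Therefore $\delta_n=0$.
\end{proof}

Next, we transfer this obstruction to an algebra with the LP. We will only impose the relations of $W$ approximately, and only where two given projections differ.

Let $F$ be the universal unital $C^*$-algebra generated by $s$ self-adjoint contractions. By a \emph{tuple} in a unital $C^*$-algebra we mean $\xi=(a,p,q)$, where $a=(a_1,\dots,a_s)$ consists of self-adjoint contractions and $p,q$ are projections. Any $r\in F$ can be evaluated at $a$. Given $r_1,\dots,r_j\in F$, put
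\[
\dft(\xi)=\max_{i\leq s,\ l\leq j}\big\{\|[a_i,p]\|,\ \|[a_i,q]\|,\ \|(p-q)r_l(a)\|\big\}.
\]
For $\varepsilon>0$, let $L(r_1,\dots,r_j;\varepsilon)$ be the universal unital $C^*$-algebra generated by a tuple $\xi$ with $\dft(\xi)\leq\varepsilon$.

\begin{prop}\label{soft}
The algebra $L=L(r_1,\dots,r_j;\varepsilon)$ has the LP and is residually finite dimensional.
\end{prop}

\begin{proof}
Let $(a,p,q)$ be the universal tuple. The tuple
\[
(a,p,q)\oplus(a,q,p)\oplus(0,1-p,1-p)\oplus(0,1-q,1-q)
\]
defines a $^*$-homomorphism $\alpha:L\to\M_4(L)$ which has $\id_L$ as a direct summand. We claim that arbitrarily close to this tuple there is one which is joined to a scalar tuple by a path along which $\dft<\varepsilon$.

Let $q_\theta$ be the conjugate of $p\oplus q$ by the scalar rotation through the angle $\theta\in[0,\pi/2]$. Then $q_0=p\oplus q$ and $q_{\pi/2}=q\oplus p$. Moreover, $\|[a_i\oplus a_i,q_\theta]\|\leq\varepsilon$ and
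\[
q_\theta-q_0=\sin\theta\begin{pmatrix}-\sin\theta&\cos\theta\\ \cos\theta&\sin\theta\end{pmatrix}\otimes(p-q),
\]
where the matrix is unitary. Take $\theta_0<\pi/2$ close to $\pi/2$. Then take $\lambda<1$ so close to $1$ that $\sin\theta_0\,\|(p-q)r_l(\lambda a)\|<\varepsilon$ for all $l$. With $p'=(1-p)\oplus(1-q)$, consider
\[
(\lambda a\oplus\lambda a\oplus0\oplus0,\ q_0\oplus p',\ q_\theta\oplus p').
\]
First move $\theta$ from $\theta_0$ to $0$, after which the two projections coincide. Then move $\lambda$ to $0$. Finally, move the common projection $p\oplus q\oplus(1-p)\oplus(1-q)$ through projections to a scalar one. We have $\dft<\varepsilon$ throughout, which proves the claim.

Let $Z=\{f\in C([0,1],L):f(0)\in\C1\}$ be the unitisation of the cone over $L$. The path is a tuple in $\M_4(Z)$ with $\dft<\varepsilon$, so it defines a $^*$-homomorphism $\Theta:L\to\M_4(Z)$. We can make $\operatorname{ev}_1\circ\Theta$ as close to $\alpha$ as we like in the point-norm topology.

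Let $\Phi:Z\to(D_n)_\infty$ be any unital $^*$-homomorphism, with each $D_n$ unital. Self-adjoint contractions and projections lift from $(\M_4(D_n))_\infty$, and since $\dft<\varepsilon$ in the quotient, the lifted tuples satisfy $\dft\leq\varepsilon$ for large $n$. So $\Phi\circ\Theta$ is represented, for large $n$, by unital $^*$-homomorphisms $\Pi_n:L\to\M_4(D_n)$.

Apply this first to the unitisation of the map \eqref{cone} associated to a surjection $\varpi:P\to L$. Then $\varpi(\Pi_n(b))\to\Theta(b)(1)$ for all $b\in L$. Taking top left corners and varying $\Theta$, we get ucp maps $L\to P$ whose compositions with $\varpi$ converge pointwise to $\id_L$. Thus $L$ has the LP by Lemma \ref{criterion}.

Since cones are quasidiagonal \cite{Voi}, we can also take $\Phi$ to be injective, with each $D_n$ a matrix algebra. Then $\limsup_n\|\Pi_n(b)\|\geq\|\Theta(b)(1)\|$, which can be made arbitrarily close to $\|\alpha(b)\|=\|b\|$. So $L$ is residually finite dimensional.
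\end{proof}

We can now give the first example. In particular, the trace which it inherits from $\R$ is faithful and amenable, but not quasidiagonal.

\begin{prop}\label{example}
There is a separable, unital, residually finite dimensional $C^*$-subalgebra $L\subseteq\R$ with the LP, containing projections $p$ and $q$ with $\tr(p)-\tr(q)=\frac12$, such that $\kappa=[p]-[q]$ has the following property. If $C$ is $\C$ or $C_0(\mathbb{R}^2)$ and $\beta$ generates $K_0(C)$, then
\begin{equation}\label{invisible}
\ind\psi_*(\beta\times\kappa)=0
\end{equation}
for every $^*$-homomorphism $\psi:C\otimes L\to(\M_{k(n)})_\infty$.
\end{prop}

\begin{proof}
Write $W=F/\mathcal{N}$ for a suitable $s$, and let $(r_l)$ be a dense sequence in $\mathcal{N}$. The algebras $L_j=L(r_1,\dots,r_j;1/j)$ form an inductive system with surjective connecting maps. In the limit $L_\infty$, the projections $p$ and $q$ commute with the image of $F$, and $p-q$ annihilates the image of $\mathcal{N}$.

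The universal unital algebra generated by two projections is nuclear, being the group algebra of the infinite dihedral group. Let $C_1$ be its ideal generated by $p-q$, and choose $\beta_1\in K_0(C_1)$ mapping to $[p]-[q]$. Multiplication gives a $^*$-homomorphism $C_1\otimes F\to L_\infty$ which vanishes on $C_1\otimes\mathcal{N}$. So we get a $^*$-homomorphism $C_1\otimes W\to L_\infty$ sending $\beta_1\times[1_W]$ to $\kappa$. Proposition \ref{obstruction}, applied to $C\otimes C_1$, now shows that \eqref{invisible} holds for $L_\infty$.

We claim that \eqref{invisible} holds for $L_j$ when $j$ is large. Otherwise, as $L_{j+1}$ is a quotient of $L_j$, there is for every $j$ a $^*$-homomorphism $\psi_j$ on $C\otimes L_j$ violating it. Write $\beta\times\kappa=[e]-[1_r]$, where $e$ is a projection over the unitisation of $C\otimes L_1$ with scalar part $1_r$. Enumerate a countable dense $\mathbb{Q}[i]$-$^*$-subalgebra $X$ of $C\otimes L_1$ containing the entries of $e-1_r$. Represent $\psi_j$ on $X$ by a sequence of maps $\psi_{j,n}$ into matrix algebras. We can choose $n(j)$ so that
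\begin{itemize}
\item on the first $j$ elements $x$ of $X$, the map $\psi_{j,n(j)}$ is a $^*$-homomorphism up to $1/j$, and $\|\psi_{j,n(j)}(x)\|\leq\|x\|_{C\otimes L_j}+1/j$;
\item the image of $e$ under $\psi_{j,n(j)}$ is within $1/(4j)$ of a projection whose rank differs from that of the image of $1_r$.
\end{itemize}
Then $(\psi_{j,n(j)})_j$ defines a $^*$-homomorphism on $C\otimes L_\infty$ violating \eqref{invisible}, a contradiction.

Take $L=L_j$ with $j$ large enough for both choices of $C$. By Proposition \ref{soft}, $L$ has the LP and a separating sequence of finite dimensional representations. In each of these, $p$ and $q$ have the same rank, by \eqref{invisible} for a constant sequence. There is also a $^*$-homomorphism $L\to W\subseteq\R$ which extends the quotient map on $F$ and sends $p$ to $1$ and $q$ to $0$. Together, these embed $L$ into $\R\oplus\prod_n\M_{k(n)}$. Embed the latter unitally into $\R$ so that the unit of the first summand has trace $\frac12$.
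\end{proof}

\section{Main results}

We will prove Theorem \ref{thmB} by adjoining solutions to two kinds of relations. The first kind makes positive elements full and pins down the trace. The second kind produces the WEP. There are three steps: we show that an approximate solution on part of a space can be completed to an exact solution, we deduce that adjoining a solution preserves embeddability into $\R$, and we deduce that it preserves the lifting properties.

Let $A\subseteq\R$ be a separable unital $C^*$-subalgebra. Let $U_1=1$, and let $U_2,U_3,\dots$ be the canonical generators of $P$.

\begin{defn}\label{relations}
We consider the following relations with coefficients in $A$.
\begin{enumerate}[(I)]
\item Given a positive contraction $x\in A$ and integers $k,m\geq1$ with $m/k<\tr(\chi_{(3/4,1]}(x))$, the unknown is a $k\times m$ matrix $w$, subject to
\[
w^*w\leq1,\qquad w^*(1_k\otimes x)w\geq\tfrac12.
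\]
\item Given $a_1,\dots,a_l\in\M_r(A)$ with $\|\sum_iU_i\otimes a_i\|_{\min}<1$, the unknowns are self-adjoint $r\times r$ matrices $b_i$ and $c_i$, subject to
\[
\begin{pmatrix}b_i&a_i\\a_i^*&c_i\end{pmatrix}\geq0\quad(1\leq i\leq l),\qquad\sum_ib_i\leq1,\qquad\sum_ic_i\leq1.
\]
\end{enumerate}
If $\pi:A\to N$ is a unital $^*$-homomorphism, a \emph{solution over $\pi$} consists of matrices over $N$ which satisfy the relation when the coefficients are replaced by their images. It has \emph{margin} $\gamma>0$ if each inequality holds with $\gamma1$ to spare.
\end{defn}

Fix one such relation, and let $A'$ be the universal unital $C^*$-algebra generated by $A$ and the entries of a solution. Thus solutions over $\pi$ correspond to extensions of $\pi$ to $A'$.

We will use two sources of solutions. For type (I), suppose that $e\in N$ is a projection with $e\pi(x)e\geq\frac34e$, and that $v$ is a $k\times m$ isometry with $vv^*\leq1_k\otimes e$. Then $w=(9/10)^{1/2}v$ is a solution with margin $1/10$.

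For type (II), suppose that $N$ is an injective von Neumann algebra, and put $\mu=\|\sum_iU_i\otimes a_i\|_{\min}$. The map $\ell^\infty_l\to\M_r(N)$ sending the $i$th basis vector to $\pi(a_i)$ has cb-norm at most $\mu$. By \cite[Theorem 8.3]{Pau} and injectivity, it is the off-diagonal corner of a completely positive map whose diagonal corners have norm at most $\mu$. This gives a solution with $\sum_ib_i\leq\mu$ and $\sum_ic_i\leq\mu$. Adding $\gamma=(1-\mu)/(l+1)$ to each $b_i$ and $c_i$, we get a solution with margin $\gamma$.

In the following lemma, $t$ denotes the identity function on $(0,1]$.

\begin{lemma}\label{window}
Let $\pi_n:A\to N_n$ be unital $^*$-homomorphisms, inducing $\pi:A\to(N_n)_\infty$. Let $\Phi:C_0((0,1])\otimes A'\to(N_n)_\infty$ be a $^*$-homomorphism, and put $h=\Phi(t\otimes1)$. Suppose that
\begin{enumerate}[(i)]
\item $h\pi(a)h=\Phi(t^2\otimes a)$ for all $a\in A$;
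\item there are solutions over the $\pi_n$ with a common margin $\gamma>0$, and, in type (I), the induced solution $w^0$ over $\pi$ satisfies $(1_k\otimes h)w^0=0$.
\end{enumerate}
Then the $\pi_n$ extend to $^*$-homomorphisms $\Pi_n:A'\to N_n$ such that the induced map $\Pi:A'\to(N_n)_\infty$ satisfies
\begin{equation}\label{agree}
\Pi(b)\Phi(f\otimes1)=\Phi(f\otimes b)\qquad\big(b\in A',\ f\in C_0((\tfrac12,1])\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $tC_0((0,1])$ is dense in $C_0((0,1])$, condition (i) gives
\[
\Phi(f\otimes b)\pi(a)\Phi(f'\otimes b')=\Phi(ff'\otimes bab')
\]
for all $f,f'\in C_0((0,1])$, $a\in A$, and $b,b'\in A'$. Expanding $X^*X$ for $X=\pi(a)\Phi(f\otimes b)-\Phi(f\otimes ab)$, we find that
\begin{equation}\label{module}
\pi(a)\Phi(f\otimes b)=\Phi(f\otimes ab).
\end{equation}
In particular, $h$ commutes with $\pi(A)$.

Let $g=\min(2t,1)$, and for $0\leq\lambda\leq1$ put $s_\lambda=(1-\lambda g(h))^{1/2}$, acting diagonally on matrices. Write $w$, or $b_i,c_i$, for the universal solution in $A'$. Use the superscript $0$ for the solution over $\pi$ given by (ii).

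In type (I), set
\[
w^\lambda=\lambda^{1/2}\Phi(g^{1/2}\otimes w)+w^0s_\lambda.
\]
By (ii), the range of $\Phi$ annihilates the entries of $w^0$ from the left. Together with \eqref{module}, this makes the cross terms vanish in the following products, so
\begin{align*}
(w^\lambda)^*w^\lambda&\leq\lambda g(h)+(1-\gamma)s_\lambda^2=1-\gamma s_\lambda^2,\\
(w^\lambda)^*(1_k\otimes\pi(x))w^\lambda&\geq\tfrac12\lambda g(h)+(\tfrac12+\gamma)s_\lambda^2=\tfrac12+\gamma s_\lambda^2.
\end{align*}

In type (II), set
\[
b_i^\lambda=\lambda\Phi(g\otimes b_i)+s_\lambda b_i^0s_\lambda,\qquad c_i^\lambda=\lambda\Phi(g\otimes c_i)+s_\lambda c_i^0s_\lambda.
\]
By \eqref{module}, we also have $\pi(a_i)=\lambda\Phi(g\otimes a_i)+s_\lambda\pi(a_i)s_\lambda$. Hence the $i$th block matrix is at least $\gamma s_\lambda^2$, and both $\sum_ib_i^\lambda$ and $\sum_ic_i^\lambda$ are at most $1-\gamma s_\lambda^2$.

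As $s_\lambda^2\geq1-\lambda$, in both cases we have a solution over $\pi$ with margin $\gamma(1-\lambda)$ when $\lambda<1$. Fix representing sequences for the ingredients of the formulae, with $h$ represented by positive contractions and self-adjoint matrices by self-adjoint ones. The formulae then make sense in each $N_n$, and they are continuous in $\lambda$, uniformly in $n$. They give a solution over $\pi_n$ for every $n$ when $\lambda=0$, and for all large $n$ when $\lambda<1$ is fixed. Letting $\lambda_n\to1$ slowly enough, we obtain solutions over the $\pi_n$ which represent the solution with $\lambda=1$. Let $\Pi_n$ be the corresponding extensions.

If $f\in C_0((\frac12,1])$, then $fg=f$ and $s_1\Phi(f\otimes b')=0$. Thus
\[
\Pi(b)\Phi(f\otimes b')=\Phi(f\otimes bb')\qquad(b'\in A')
\]
whenever $b$ is an entry of $w$, $b_i$, or $c_i$. By (ii), this also holds for the entries of $w^*$, and by \eqref{module} it holds for $b\in A$. The set of $b$ with this property is a closed subalgebra, so it is all of $A'$.
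\end{proof}

To apply this with $N_n=\R$, we need a matrix form of excision. We include the short proof.

\begin{lemma}\label{excision}
Let $\theta:A\to\M_k$ be ucp, let $\mathcal{F}\subseteq A$ be finite, and let $\delta>0$. Then there is an injective $^*$-homomorphism $\iota:\M_k\to\R$ with $\tr(\iota(1))<\delta$ and $\|\iota(1)a\iota(1)-\iota(\theta(a))\|<\delta$ for all $a\in\mathcal{F}$.
\end{lemma}

\begin{proof}
We may assume that $1\in\mathcal{F}$. The formula $\omega(e_{ij}\otimes a)=\theta(a)_{ij}/k$ defines a state on $\M_k(A)$, which we extend to $\M_k(\R)$. This algebra is simple and infinite dimensional, so its pure states are dense in its state space, and $\omega$ can be excised \cite{AAP}. Passing to a spectral projection of an excising element, we get a non-zero projection $e\in\M_k(\R)$ with $e(e_{ij}\otimes a)e\approx\omega(e_{ij}\otimes a)e$ for $a\in\mathcal{F}$, to any prescribed accuracy.

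Choose a non-zero projection $f\in\R$ of trace less than $\delta/k$, and a column $v=(v_i)$ over $\R$, with $v^*v=f$ and $vv^*\leq e$. The row $Y=k^{1/2}(v_1,\dots,v_k)$ satisfies $Y^*aY\approx\theta(a)\otimes f$ for $a\in\mathcal{F}$. Replacing $Y$ by the partial isometry in its polar decomposition, we may assume that $Y^*Y=1_k\otimes f$. Put $\iota(y)=Y(y\otimes f)Y^*$.
\end{proof}

\begin{prop}\label{embeds}
The map $a\mapsto a\otimes1$ extends to an embedding of $A'$ into $\R\vn\R$. In particular, $A\subseteq A'$.
\end{prop}

\begin{proof}
Represent $A'$ faithfully on a separable Hilbert space $K$. Let $(e_n)$ be an approximate unit for the compact operators which is quasicentral for $A'$ and consists of finite rank operators. Let $K_n$ be the range of $e_n$, and let $\theta_n:A\to\B(K_n)$ be the compression. By Lemma \ref{excision}, there are embeddings $\iota_n:\B(K_n)\to\R$ such that
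\[
\tr(\iota_n(1))\to0\quad\text{and}\quad\|\iota_n(1)a\iota_n(1)-\iota_n(\theta_n(a))\|\to0\quad(a\in A).
\]
By quasicentrality, $f\otimes b\mapsto(f(e_n)b)_n$ defines a $^*$-homomorphism from $C_0((0,1])\otimes A'$ into the subalgebra $(\B(K_n))_\infty$ of $(\B(K))_\infty$. Composing with $(\iota_n)$ gives $\Phi:C_0((0,1])\otimes A'\to(\R)_\infty$. It satisfies condition (i) of Lemma \ref{window}, with each $\pi_n$ equal to the inclusion $A\subseteq\R$.

For type (II), condition (ii) holds because $\R$ is injective. For type (I), after discarding finitely many $n$, the projection $\chi_{(3/4,1]}(x)\wedge(1-\iota_n(1))$ has trace greater than $m/k$. So there is a $k\times m$ isometry with range under its $k$-fold amplification. This gives a solution with margin $1/10$ which is annihilated by $\iota_n(1)$, and (ii) follows.

We obtain $^*$-homomorphisms $\Pi_n:A'\to\R$ which are the identity on $A$. Take a positive contraction $f\in C_0((\frac12,1])$ with $f(1)=1$. Then $f(e_n)\to1$ strongly, so \eqref{agree} gives
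\[
\limsup_n\|\Pi_n(b)\|\geq\|\Phi(f\otimes b)\|=\limsup_n\|f(e_n)b\|=\|b\|.
\]
If $(f_n)$ are non-zero orthogonal projections in $\R$ with sum $1$, then $b\mapsto\sum_n\Pi_n(b)\otimes f_n$ is the required embedding.
\end{proof}

The same lemma, applied to Stinespring dilations, takes care of the lifting properties.

\begin{prop}\label{lifts}
If $A$ has the LLP, then so does $A'$. If $A$ has the LP and the relation is of type (I), then $A'$ has the LP, and there is a ucp map $A'\to A$ which is the identity on $A$.
\end{prop}

\begin{proof}
Fix a surjection $\varpi:P\to A'$ and a faithful unital representation $\rho:A\to\B(\ell^2)$ of infinite multiplicity. Put $D=\B(H)$ in the first case and $D=P$ in the second. There are ucp maps $\psi_n:A\to D$ such that $\psi_n(a)\in\varpi^{-1}(a)$ for each $a$ in a countable dense subset $A_0$ of $A$ and all large $n$. Indeed, in the first case we take local lifts and extend them by Arveson's extension theorem, and in the second we take a single global lift.

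In the first case, let $\pi_n$ be the direct sum of $\rho$ and the minimal Stinespring dilation of $\psi_n$. It acts on a separable Hilbert space, and we let $N_n$ be the bounded operators on this space. In the second case, let $\pi_n$ be the natural action on the Hilbert $P$-module $(A\otimes_{\psi_n}P)\oplus(\ell^2\otimes P)$, where $A$ acts by $\rho\otimes1$ on the second summand, and let $N_n$ be the adjointable operators. In both cases, $D$ is a corner of $N_n$ orthogonal to the summand on which $\rho$ acts, and the compression of $\pi_n$ to this corner is $\psi_n$.

Let $\Phi:C_0((0,1])\otimes A'\to(P)_\infty\subseteq(N_n)_\infty$ be the map \eqref{cone}. Passing to a subsequence of the approximate unit, we can arrange that $\|(1-e_n)(\psi_n(a)-\tilde a)\|\to0$ for all $a\in A_0$, where $\tilde a\in P$ is a fixed lift of $a$. This gives condition (i) of Lemma \ref{window}.

For type (II), we are in the first case, so $N_n$ is injective and condition (ii) holds. For type (I), the range $K$ of $\chi_{(3/4,1]}(\rho(x))$ is infinite dimensional. In the first case, $m$ copies of the whole Hilbert space embed isometrically into $K$. In the second, $m$ copies of the whole module embed into $K\otimes P$ by an adjointable isometry, by Kasparov's stabilisation theorem. Either way, we get a solution with margin $1/10$ which is annihilated by the corner $D$. So (ii) holds again.

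Let $\Pi_n$ be given by Lemma \ref{window}. Take a positive contraction $f\in C_0((\frac12,1])$ with $f(1)=1$, and put $k_n=f(1-e_n)\in P$. The maps $\psi_n'(b)=k_n\Pi_n(b)k_n$ are cpc and take values in $D$. By \eqref{agree},
\[
\|\psi_n'(\varpi(y))-k_n^2y\|\to0\qquad(y\in P).
\]
Since $\varpi(k_n^2y)=\varpi(y)$, Lemma \ref{criterion} shows that $A'$ has the required lifting property.

Finally, the same construction gives a solution of a type (I) relation over the action $\id\oplus(\rho\otimes1)$ of $A$ on the Hilbert $A$-module $A\oplus(\ell^2\otimes A)$. Compressing the resulting action of $A'$ to the first summand gives the ucp map $A'\to A$.
\end{proof}

It remains to iterate these two propositions.

\begin{proof}[Proof of Theorem \ref{thmB}]
Using Proposition \ref{embeds} and $\R\vn\R\cong\R$, we construct a chain $A=A_1\subseteq A_2\subseteq\cdots$ with $A_j\subseteq\R^{\vn j}$, where $A_{j+1}=A_j'$ for one relation with coefficients in $A_j$. In the LP case we only use relations of type (I), and in the LLP case we use both types.

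For each $j$, fix a countable dense set of positive contractions in $A_j$, and countable dense sets of $l$-tuples in $\M_r(A_j)$ for all $l$ and $r$. These give countably many relations. The requirements in Definition \ref{relations} persist in larger algebras, since the inclusions preserve traces and minimal tensor norms. By the usual bookkeeping, we can arrange that each of these relations, of the permitted types, is treated at some stage. Let $B_0\subseteq\R^{\vn\infty}$ be the norm closure of $\bigcup_jA_j$.

We first check the lifting properties. Fix a surjection $P\to B_0$. In the LP case, Proposition \ref{lifts} shows that each $A_j$ has the LP, and gives ucp maps $B_0\to A_j$ which are the identity on $A_j$. Compose these with ucp lifts $A_j\to P$ of the inclusions. Lemma \ref{criterion} then shows that $B_0$ has the LP. In the LLP case, each $A_j$ has the LLP. Take ucp lifts on an increasing sequence of finite dimensional operator systems in $\bigcup_jA_j$ with dense union, and extend them to ucp maps $B_0\to\B(H)$. Lemma \ref{criterion} shows that $B_0$ has the LLP.

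Next, we show that $B_0$ has the WEP in the LLP case. Let $X=\sum_{i\leq l}U_i\otimes a_i$, where $a_i\in\M_r(B_0)$ and $\|X\|_{\min}<1$. Suppose that $(a_i)$ is one of our chosen tuples, and let $b_i,c_i\in\M_r(B_0)$ be a solution. Conjugate the $i$th block matrix by $U_i\oplus1$ and sum over $i$. This gives
\[
\begin{pmatrix}1\otimes\sum_ib_i&X\\X^*&1\otimes\sum_ic_i\end{pmatrix}\geq0
\]
over $P\otimes_{\max}B_0$, so $\|X\|_{\max}\leq1$. By density, the minimal and maximal norms agree at all matrix levels on $\operatorname{span}\{U_i\}\odot B_0$. Since the $U_i$ are unitaries which include $1$ and generate $P$, Pisier's theorem \cite[Theorem 1]{Pis96} gives $P\otimes_{\max}B_0=P\otimes B_0$. Hence $B_0$ has the WEP.

Now let $z\in B_0$ be positive, and suppose that $m/k<\tr(\chi_{(0,\infty)}(z))$. For large $N$, the element $y=\min(Nz,1)$ satisfies $m/k<\tr(\chi_{\{1\}}(y))$. Take one of our chosen positive contractions $x$ with $\|x-y\|<1/4$. Then $\chi_{\{1\}}(y)\wedge\chi_{[0,3/4]}(x)=0$, so $m/k<\tr(\chi_{(3/4,1]}(x))$. The corresponding solution $w$ over $B_0$ satisfies $w^*(1_k\otimes y)w\geq1/4$. Thus $1_m$ is Cuntz subequivalent to $1_k\otimes z$.

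Since $\tr$ is faithful, every non-zero positive element of $B_0$ is full, so $B_0$ is simple. Moreover, if $\sigma$ is a normalised $2$-quasitrace on $B_0$, then the associated dimension functions \cite{BH} satisfy $d_\sigma(z)\geq d_{\tr}(z)$ for all $z\geq0$. Therefore
\[
\sigma(z)=\int_0^\infty d_\sigma((z-\lambda)_+)\,d\lambda\geq\tr(z).
\]
Applying this to both $z$ and $1-z$ for a positive contraction $z$ gives $\sigma=\tr$.

Finally, put $B=B_0\otimes\Q\subseteq\R^{\vn\infty}\vn\R$, and identify the tensor product of all but the first factor with $\R$. Then $B$ is simple and $\Q$-stable. It has a unique normalised $2$-quasitrace, because such a quasitrace is continuous and is determined on each $\M_k(B_0)$ by its restriction to $B_0$ \cite{BH}. Tensoring with a separable nuclear algebra preserves the LP \cite[Corollary 2.6]{Kir}, and it preserves the LLP and the WEP by Proposition \ref{kirchberg}.
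\end{proof}

Theorem \ref{thmA} now follows because the obstruction in Proposition \ref{example} passes to every unital subalgebra of $\R$ which contains $L$ and has a unique trace.

\begin{proof}[Proof of Theorem \ref{thmA}]
Apply the two cases of Theorem \ref{thmB} to the algebra $L$ from Proposition \ref{example}, and identify $\R\vn\R$ with $\R$. This gives $B_1$ and $B_2$. Let $B$ be either of them. Its unique trace $\tau$ is the restriction of $\tr$, so it is amenable and $\tau(p)-\tau(q)=\frac12$. As $B$ is simple, stably finite, and $\Q$-stable, it has stable rank one \cite[Corollary 6.6]{Ror1}. As it has a unique normalised $2$-quasitrace, it has real rank zero \cite[Theorem 7.2]{Ror2}. This proves (i).

For (ii), suppose that $\psi:B\to(\M_{k(n)})_\infty$ is a non-zero $^*$-homomorphism. Cutting down by projections which lift $\psi(1)$ and discarding the zero coordinates, we may assume that $\psi$ is unital. The limit of the normalised matrix traces along a free ultrafilter gives a trace on $B$, which must be $\tau$. By \eqref{invisible} with $C=\C$, projections lifting $\psi(p)$ and $\psi(q)$ eventually have the same rank. Thus $\tau(p)=\tau(q)$, a contradiction. Quasidiagonality of $\tau$ would give a unital $^*$-homomorphism of this kind, so $\tau$ is not quasidiagonal.

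For (iii), take $\kappa=[p]-[q]$ and $\zeta\in\KK(B,\Q)$. Restrict $\zeta$ to $L$, pass to $E$-theory, and use Bott periodicity (see \cite[Chapter 25]{Bla}). This gives an asymptotic morphism from $C_0(\mathbb{R}^2)\otimes L$ to $\Q\otimes\mathcal{K}$ sending $\beta\times\kappa$ to $\zeta_*(\kappa)$, where $\beta$ is the Bott class. Evaluating at integer times, we get a $^*$-homomorphism $\psi$ into $(\Q\otimes\mathcal{K})_\infty$ for which $\ind\psi_*(\beta\times\kappa)$ is the constant sequence $\zeta_*(\kappa)$. By separability, there are matrix subalgebras $\M_{k(n)}\subseteq\Q\otimes\mathcal{K}$ such that $\psi$ takes values in $(\M_{k(n)})_\infty$. Hence $\zeta_*(\kappa)=0$ by \eqref{invisible}.

On the other hand, $\tau(\kappa)=\frac12$, so $\kappa$ has infinite order. Therefore some homomorphism $K_0(B)\to\mathbb{Q}=K_0(\Q)$ does not vanish on $\kappa$. The UCT would lift it to an element of $\KK(B,\Q)$, so $B$ does not satisfy the UCT.
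\end{proof}

Our obstruction is $K$-theoretic, so it leaves open whether the LLP can replace exactness in Gabe's theorem.

\begin{question}
Is every faithful amenable trace on a separable $C^*$-algebra with the LLP and the UCT quasidiagonal?
\end{question}

\end{document}
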